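\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\p}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
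\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\title{Regularization of birational automorphisms with factorizations of bounded length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for regularizability in every dimension. In characteristic zero, a group of birational automorphisms of a smooth projective variety is conjugate to a group of regular automorphisms of a projective variety if and only if its elements are compositions of a bounded number of blow-ups and blow-downs with smooth irreducible centers. We also prove a numerical criterion which extends Weil's regularization theorem, and we deduce that finitely many commuting regularizable maps have a common regularization.
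\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d\geqslant 2$ over an algebraically closed field $k$ of characteristic~$0$. We call a subgroup $G\subset\Bir(X)$ \emph{regularizable} if a birational map $X\dashrightarrow Y$ to a projective variety conjugates $G$ into $\Aut(Y)$. The term \emph{projectively regularizable} is also in use. By functorial resolution of singularities, $Y$ can then be chosen smooth. A single map is regularizable if the group it generates is.

The problem is to recognize regularizable maps and groups without knowing $Y$ in advance. The closest earlier results are the following.
\begin{itemize}
\item A group whose elements have bounded degree is regularizable. This goes back to Weil \cite{Weil}.

\item On a surface, degree growth decides the question in many cases \cite{DF,BC}, and there is a complete answer in terms of base points. By Blanc and D\'eserti \cite{BD}, a map is regularizable exactly when its iterates have a bounded number of base points; otherwise this number grows linearly. Lonjou and Urech \cite{LU} showed that the smooth projective models of a surface, joined by blow-ups, form a $\mathrm{CAT}(0)$ cube complex. This gives the same criterion for groups.

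\item In any dimension, \cite{CC,Cor,LU} give criteria for a group to act regularly, or by pseudo-automorphisms, on a model which need not be complete. This property is much weaker: it holds for all monomial maps and all polynomial automorphisms. See \cite{Kuz26} for a comparison of these notions.

\item For $d\geqslant3$ and maps of unbounded degree growth, the known results are mostly obstructions. They come from degrees \cite{CDX,LB} or from invariant surfaces \cite{BK,BCK}. Kuznetsova \cite{Kuz22} found an obstruction for pseudo-automorphisms $\varphi$ of threefolds whose dynamical degrees satisfy $\lambda_1^2>\lambda_2$. It is a curve on which the leading eigenclass is negative and which, for infinitely many $m>0$, is not contained in the indeterminacy locus of $\varphi^{-m}$. She applied it to the examples of Blanc \cite{Blanc}.
\end{itemize}

In this paper we extend the surface criterion to all dimensions. By the weak factorization theorem \cite{AKMW,Wlo}, every $g\in\Bir(X)$ is a composition
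\[
X=Y_0\dashrightarrow Y_1\dashrightarrow\dots\dashrightarrow Y_N=X,
\]
where the $Y_j$ are smooth complete varieties and each arrow, or its inverse, is the blow-up of a smooth irreducible center. Let $\ell(g)$ be the least such $N$, with $\ell(g)=0$ for automorphisms. Then $\ell(gh)\leqslant\ell(g)+\ell(h)$, and replacing $X$ by another smooth projective model changes $\ell$ by a bounded function. In particular, $\ell$ is bounded on every regularizable group. Our main result is the converse.

\begin{theorem}\label{thm_main}
A subgroup $G\subset\Bir(X)$ is regularizable if and only if $\ell$ is bounded on $G$. In particular, a birational automorphism $f$ is regularizable if and only if the sequence $\ell(f^n)$ is bounded.
\end{theorem}

Equivalently, a group with a bounded orbit on the graph of smooth complete models fixes a projective vertex. Nothing is assumed about dynamical degrees, invariant fibrations or finite generation. To our knowledge the statement is new already for a single pseudo-automorphism of a threefold.

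The proof for surfaces does not carry over. Monomial maps give an action of $\SL(3,\ZZ)$ with unbounded orbits on this graph, whereas that group has bounded orbits on every $\mathrm{CAT}(0)$ cube complex. Moreover, $\ell(f^n)$ can grow logarithmically when $d=3$; see Section~\ref{sect_examples}.

Our second result is a criterion which does not mention factorizations. We write $A_X(v)$ for the log discrepancy of a divisorial valuation $v$.

\begin{theorem}\label{thm_numerical}
Fix a projective embedding of $X$. Let $G\subset\Bir(X)$ be a subgroup, and suppose that there is a constant $C$ such that for every $g\in G$:
\begin{enumerate}
\item[\textup{(1)}] $g$ contracts at most $C$ prime divisors;
\item[\textup{(2)}] $A_X(gv)\leqslant C A_X(v)$ for every divisorial valuation $v$;
\item[\textup{(3)}] the base ideal of $g$ has order at most $C$ at every point of $X$.
\end{enumerate}
Then $G$ is regularizable.
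\end{theorem}

A regularizable group satisfies these conditions on a suitable model. A group of bounded degree satisfies them on every model, so Theorem~\ref{thm_numerical} extends Weil's theorem in characteristic zero.

Since $\ell$ is subadditive, Theorem~\ref{thm_main} allows one to combine regularizations which live on different models.

\begin{corollary}\label{cor_product}
If a subgroup $G\subset\Bir(X)$ is a product $G_1G_2\cdots G_r$ of regularizable subgroups, then $G$ is regularizable. In particular:
\begin{enumerate}
\item[\textup{(1)}] finitely many commuting regularizable maps are regular on one smooth projective model;
\item[\textup{(2)}] a polycyclic group of regularizable maps is regularizable;
\item[\textup{(3)}] a birational action of $\SL(n,\ZZ)$, $n\geqslant3$, is regularizable as soon as the elementary matrix $e_{12}(1)$ acts by a regularizable map.
\end{enumerate}
\end{corollary}

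The obstruction of \cite{Kuz22} rests on the fact that the leading eigenclass of a regularizable map comes from a single model. Our proof goes in the opposite direction. As in \cite{DaF}, we let $G$ act on divisor classes on all models at once, and we show that a bound on $\ell$ forces every direction of unbounded growth to come from a single model. There are three steps.

First, a bound on $\ell$ implies that the multiplicities of a base ideal take a bounded \emph{number of values} along an orbit of valuations, although the values may be large. A variant of B.~H.~Neumann's covering lemma then shows that the unbounded directions span a finite-dimensional space. Second, these directions are Cartier classes. The geometric input here is Proposition~\ref{prop_limit}, on limits of base ideals. Third, once these classes are realized on $X$, the multiplicities of the base ideals are bounded. A suitably twisted sum of all the base ideals is then coherent, and translates of an open subset of its blow-up glue to an invariant complete model, much as in Weil's construction. The proof uses ultrafilters and gives no effective description of the regularization.

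Section~\ref{sect_preliminaries} contains notation and two lemmas about functions on groups. In Section~\ref{sect_model} we construct the invariant model and prove Theorem~\ref{thm_numerical}. Section~\ref{sect_limits} is devoted to limits of base ideals. Theorem~\ref{thm_main} and Corollary~\ref{cor_product} are proved in Section~\ref{sect_proof}, and Section~\ref{sect_examples} gives examples.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}\label{sect_preliminaries}

\subsection{Models and divisors}
Put $\KK=k(X)$. A \emph{model} is a normal variety with an identification of its function field with $\KK$. The group $\Bir(X)$ acts on models, valuations, divisors and ideals by transport of structure, and $g$ is a regular automorphism of a model $Y$ exactly when $gY=Y$.

Let $\cV$ be the set of divisorial valuations of $\KK$ with value group $\ZZ$, and let $\cP(Y)\subset\cV$ be the set of prime divisors of $Y$. On functions $\psi$ on $\cV$ the action is $(g\psi)(v)=\psi(g^{-1}v)$. If $Y$ is smooth and complete, its log discrepancy $A_Y\colon\cV\to\ZZ_{>0}$ satisfies $A_{gY}=gA_Y$ and Izumi's inequality
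\begin{equation}\label{eq_izumi}
v(\fa)\leqslant A_Y(v)\ord_p(\fa),
\end{equation}
where $\fa$ is an ideal and $p$ is the center of $v$; see \cite[\S5]{JM}. We set $\|\psi\|=\sup_v|\psi(v)|/A_X(v)$.

We identify a $\QQ$-divisor $D$ on a smooth complete model with the function $v\mapsto v(D)$. Such functions are the \emph{Cartier $b$-divisors}, and they have finite norm. Real coefficients give the \emph{$\RR$-Cartier $b$-divisors}. If $Y$ is smooth and complete and $\psi$ is non-zero at only finitely many elements of $\cP(Y)$, the \emph{trace} of $\psi$ is the divisor $\psi_Y=\sum_{P\in\cP(Y)}\psi(P)P$. We view it again as a function on $\cV$.

For a smooth projective model $Y$, let $N^1(Y)$ be the $\QQ$-vector space of numerical classes of divisors. Let $\cW=\varprojlim N^1(Y)$, the limit under push-forward, and let $\cC=\varinjlim N^1(Y)\subset\cW$, the limit under pull-back. The component of $Z\in\cW$ on $Y$ is denoted by $Z_Y$. A function $\psi\colon\cV\to\QQ$ with finite traces has a class $[\psi]\in\cW$.

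For a birational morphism $\pi\colon Y\to X$, the difference $\pi^*Z_X-Z_Y$ is the class of a unique exceptional divisor. Its coefficients, for varying $Y$, define a function $m_X(Z)\colon\cV\to\QQ$ which vanishes on $\cP(X)$. The pair $(Z_X,m_X(Z))$ can be prescribed arbitrarily, and
\begin{equation}\label{eq_m}
Z=Z_X-[m_X(Z)],\qquad m_X([\psi])=\psi_X-\psi .
\end{equation}
Thus $Z\in N^1(X)$ if and only if $m_X(Z)=0$, and $Z\in\cC$ if and only if $m_X(Z)$ is Cartier.

Let $\cW^\vee$ be the space of linear forms on $\cW$ which factor through some $N^1(Y)$. It is spanned by the forms which depend only on $Z_X$ and the forms $m_v(Z)=m_X(Z)(v)$. The space $\cW$ is the full dual of $\cW^\vee$.

Let $H$ be a very ample divisor on $X$. We denote by $\fb_g\subset\cO_X$ the base ideal of the map $X\dashrightarrow gX$, where $gX$ is embedded by $|gH|$. As a self-map of $X$, this map is $g^{-1}$. For $\alpha\in N^1(X)$ choose $q$ such that $qH\pm\alpha$ are nef. By the negativity lemma $m_X$ is non-negative on nef classes, so
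\begin{equation}\label{eq_base}
m_v(gH)=v(\fb_g),\qquad |m_v(g\alpha)|\leqslant q\, v(\fb_g).
\end{equation}

\subsection{Chains of blow-ups}
A \emph{chain} of length $N$ is a sequence of smooth complete models $Y_0,\dots,Y_N$ such that, for each $j$, one of $Y_{j-1},Y_j$ is the blow-up of the other along a smooth irreducible center of codimension at least~$2$. Let $E_j$ be the exceptional divisor of this blow-up, viewed as a function $\cV\to\ZZ_{\geqslant0}$. The number $\ell(g)=\ell(g^{-1})$ is the least length of a chain from $X$ to $gX$.

\begin{lemma}\label{lemma_chain}
For a chain of length $N$ the following holds.
\begin{enumerate}
\item[\textup{(1)}] The symmetric difference of $\cP(Y_0)$ and $\cP(Y_N)$ has at most $N$ elements.
\item[\textup{(2)}] We have $d^{-N}A_{Y_0}\leqslant A_{Y_N}\leqslant d^NA_{Y_0}$ and $E_j\leqslant d^NA_{Y_0}$.
\item[\textup{(3)}] If $Y_0,Y_N$ are projective and $\alpha\in N^1(Y_N)$, then $m_{Y_0}(\alpha)$ is a linear combination of $E_1,\dots,E_N$.
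\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. If $Y'\to Y$ is the blow-up of a center of codimension $c$, with exceptional divisor $E$, then $A_Y=A_{Y'}+(c-1)E$. Also $E\leqslant A_{Y'}$, because $E$ is smooth. Hence $A_{Y'}\leqslant A_Y\leqslant dA_{Y'}$, and (2) follows.

Let $\mathcal E$ be the $\QQ$-span of the $E_j$. The sum of $\mathcal E$ and the space of $\QQ$-divisors on $Y_j$ does not depend on~$j$. So $\alpha$ is the class of $D+e$, where $D$ is a divisor on $Y_0$ and $e\in\mathcal E$, and $m_{Y_0}(\alpha)=e_{Y_0}-e$. Let $P$ be a component of $e_{Y_0}$. It is contracted at some step, since otherwise all $E_j$ would vanish at $P$. Up to the first such step, consecutive strict transforms of $P$ differ by multiples of the $E_j$, and the last of them is one of the $E_j$. Thus the divisor $P$ on $Y_0$ lies in $\mathcal E$. This proves (3).
\end{proof}

\subsection{Moderate groups}
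We call $G\subset\Bir(X)$ \emph{moderate} if it satisfies conditions (1) and (2) of Theorem~\ref{thm_numerical}. By Lemma~\ref{lemma_chain} this does not depend on the model, and it holds when $\ell$ is bounded on $G$. For a moderate group, $A_X$ is bounded on each orbit in $\cV$.

Let $G$ be moderate. If a subset of a $G$-set differs from each of its translates by a bounded number of elements, then it differs from an invariant subset by finitely many elements \cite{BPP}. Following \cite{CC}, we apply this to $\cP(X)$ and fix a $G$-invariant set $\cD\subset\cV$ whose symmetric difference with $\cP(X)$ is finite. We say that $X$ is \emph{adapted} if $\cD\subset\cP(X)$, and then we put $\partial X=\cP(X)\setminus\cD$. This is a finite set. All sufficiently high smooth projective models are adapted.

Let $\cB$ be the space of functions $\psi\colon\cV\to\QQ$ which vanish on $\cD$ and have finite norm and bounded denominators. It is $G$-invariant, and $\|g\psi\|\leqslant C\|\psi\|$. Each model has only finitely many prime divisors outside $\cD$. Hence for every $\eta\in\cW^\vee$ there are finitely many $v_i\in\cV$ and $c_i\in\QQ$ such that
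\begin{equation}\label{eq_form}
\eta([\psi])=\sum c_i\psi(v_i)\qquad\text{for all }\psi\in\cB .
\end{equation}
Put $\cM=\cC+[\cB]$. If $X$ is adapted, then $\cM=N^1(X)+[\cB]=\{Z\mid m_X(Z)\in\cB\}$ by \eqref{eq_m}.

A form $\eta\in\cW^\vee$ is \emph{bounded} if $g\mapsto\eta(gZ)$ is bounded on $G$ for every $Z\in\cM$. By \eqref{eq_form} this is automatic for $Z\in[\cB]$, so on an adapted model it suffices to test $Z\in N^1(X)$. Let
\[
W(G)\subset\cW
\]
be the common kernel of the bounded forms. It is $G$-invariant, and it does not change when $G$ is replaced by a subgroup of finite index. A form is bounded if and only if it vanishes on $W(G)$.

\begin{lemma}\label{lemma_trivial}
Suppose that $W(G)\subset\cM$. Then, for all $g$ in a subgroup of finite index and all $\alpha\in\cC$, we have $g\alpha-\alpha\in W(G)+[\cB]$.
\end{lemma}

\begin{proof}
Take $X$ adapted and put $\Lambda=\cM/(W(G)+[\cB])$. A class $Z\in\cM$ has the same image in $\Lambda$ as $Z_X$. So $\Lambda$ is finite-dimensional, and the integral Cartier classes form a $G$-invariant lattice in it. Every linear form on $\Lambda$ is induced by an element of $\cW^\vee$ which vanishes on $W(G)$ and is therefore bounded. Hence $G$ has bounded orbits in $\Lambda$, and it acts through a finite group.
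\end{proof}

\subsection{Functions with few values}
In this subsection $G$ is any group. The first lemma is modelled on Neumann's lemma about coverings by cosets \cite{Neu}.

\begin{lemma}\label{lemma_neumann}
Let $x_1,\dots,x_r$ be maps from $G$ to sets, and let $\nu$ be an integer. Suppose that $|x_i(h\Phi)|\leqslant\nu$ for every $i$, every fiber $\Phi$ of $x_i$ and every $h\in G$. If $G$ is covered by finitely many fibers of the $x_i$, then some $x_i$ has finite image.
\end{lemma}

\begin{proof}
Call $B\subset G$ \emph{thick} if for every finite $F\subset G$ there is $g$ with $Fg\subset B$. Write $G=B_1\cup\dots\cup B_r$, where $B_i$ is a finite union of fibers of $x_i$. If $B_r$ is not thick, there is a finite set $F$ such that $G=\bigcup_{i<r}F^{-1}B_i$. Each $F^{-1}B_i$ is contained in finitely many fibers of $x_i$. By induction on $r$, one of the maps $x=x_i$ admits a thick set $B$ which is a union of finitely many fibers, say $b$ of them.

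Suppose that $x$ has infinite image. Put $m=b\nu+1$, and choose a set $F$ of $m\nu$ elements on which $x$ is injective. For any $h$, the hypothesis applied to $h^{-1}$ shows that each fiber of $x$ contains at most $\nu$ elements of $hF$. Thus $x$ takes at least $m$ values on $hF$.

By thickness, choose successively $u_1,\dots,u_m$ such that
\[
u_1F^{-1}u_2F^{-1}\cdots F^{-1}u_j\subset B\qquad(1\leqslant j\leqslant m).
\]
Then choose successively $f_m,f_{m-1},\dots,f_1\in F$ such that the elements
$y_j=f_mu_m^{-1}f_{m-1}\cdots u_{j+1}^{-1}f_j$
have distinct images under $x$. For $h=y_1u_1^{-1}$ we get $h^{-1}y_j=u_1f_1^{-1}u_2\cdots f_{j-1}^{-1}u_j\in B$. So $x$ takes at least $m>b\nu$ values on $hB$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma_oscillation}
Let $c\colon G\times G\to\RR$ be a function and $\nu$ an integer. Suppose that:
\begin{enumerate}
\item[\textup{(1)}] for all $h,h'$, the number $c(g,hh')-c(g,h)-c(gh,h')$ does not depend on $g$;
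\item[\textup{(2)}] for each $h$, the function $c(\cdot,h)$ takes at most $\nu$ values;
\item[\textup{(3)}] for each $g$, the function $h\mapsto c(g,h)-c(1,h)$ is bounded.
\end{enumerate}
Then $\osc(h)=\max_g c(g,h)-\min_g c(g,h)$ is bounded on $G$.
\end{lemma}

\begin{proof}
Suppose that $\osc(h_n)\to\infty$, and take limits along a non-principal ultrafilter. The function $c_\infty(g)=\lim\,(c(g,h_n)-c(1,h_n))$ is finite by (3) and takes at most $\nu$ values by (2). Let $b$ be greater than its oscillation.

We claim that for $1\leqslant m\leqslant\nu+1$ there are $h,g_1,\dots,g_m$ such that the numbers $c(g_i,h)$ differ pairwise by more than $(\nu+1-m)b$. This is trivial for $m=1$. If it holds for some $m\leqslant\nu$, then by (1)
\[
c(g_i,hh_n)-c(g_j,hh_n)\longrightarrow c(g_i,h)-c(g_j,h)+c_\infty(g_ih)-c_\infty(g_jh).
\]
For $i\ne j$ this limit is finite and exceeds $(\nu-m)b$ in absolute value. On the other hand, $\osc(hh_n)\geqslant\osc(h_n)-\osc(h)\to\infty$. So for a suitable $n$ the function $c(\cdot,hh_n)$ has a further value far from these $m$ values. This proves the claim. The case $m=\nu+1$ contradicts (2).
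\end{proof}

\section{Construction of a regularization}\label{sect_model}

\subsection{From complete models to projective ones}
We need a form of Chow's lemma for an abstract group. For connected algebraic groups see \cite{Sum}, and for related results see \cite{JiM}. We use two facts. By Benoist's theorem \cite[Theorem 9]{Ben}, which is also used in \cite{LU}, a normal variety has finitely many maximal quasi-projective open subsets. By \cite[Corollaire 5.7.14]{RG}, if $U$ is a dense quasi-projective open subset of a complete variety, then some ideal which is trivial on $U$ has projective blow-up.

\begin{lemma}\label{lemma_chow}
If a subgroup of finite index of $G$ preserves a complete model $Y$, then $G$ is regularizable.
\end{lemma}

\begin{proof}
For a non-zero ideal $J\subset\cO_Y$, let $\pi_J\colon Y_J\to Y$ be the normalized blow-up. Consider the pairs $(J,U)$ such that $Y$ and $J$ are invariant under some subgroup $G_0$ of finite index, and $U\subset Y$ is open with $\pi_J^{-1}(U)$ quasi-projective. Choose a pair with $U$ maximal. We show that $U=Y$. Suppose not, and let $\zeta$ be a generic point of $Y\setminus U$.

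Choose an ideal $\fc$ on $Y_J$ which is trivial over $U$ and has projective blow-up. Put $I=\pi_{J*}(\fc J^n\cO_{Y_J})$ and $I_0=\pi_{J*}(J^n\cO_{Y_J})$. For large $n$, the ideal $I$ generates $\fc J^n\cO_{Y_J}$, and on the blow-up of $\fc$ it generates an invertible sheaf which is ample over $Y$. Thus $Y_I$ is the normalized blow-up of $\fc$, and it is projective.

The ideal $I_0$ is $G_0$-invariant and equals $I$ on $U$, so $I_0/I$ has finite length at $\zeta$. For $G_1\subset G_0$ of finite index, put $I(G_1)=\sum_{g\in G_1}gI\subset I_0$. Choose $G_1$ such that the length of $I(G_1)/I$ at $\zeta$ is minimal, and set $J'=I(G_1)$. Let $\Sigma\subset Y_{J'}$ be the closed set where $I$ does not generate $J'\cO_{Y_{J'}}$. It lies over $Y\setminus U$. Its complement maps to $Y_I$, hence embeds in the projective scheme $Y_I\times_YY_{J'}$, and so is quasi-projective.

Let $y_1,\dots,y_r$ be scheme points of $Y_{J'}$ over $U\cup\{\zeta\}$. We claim that some $g\in G_1$ moves all of them out of $\Sigma$. Otherwise, let $\Pi\subset (Y_{J'})^r$ be the product of their closures. The closure of $\bigcup_{g\in G_1} g\Pi$ is contained in $\bigcup_i\mathrm{pr}_i^{-1}(\Sigma)$. An irreducible component of this closure which contains $\Pi$ lies in a single $\mathrm{pr}_i^{-1}(\Sigma)$, and its stabilizer $G_2\subset G_1$ has finite index. Then $G_2y_i\subset\Sigma$. Hence $y_i$ lies over $\zeta$, and $I(G_2)$ does not generate $J'\cO_{Y_{J'}}$ at $y_i$. This contradicts the choice of $G_1$.

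So every finite set of points over $U\cup\{\zeta\}$ lies in a quasi-projective open subset. By Benoist's theorem one such subset contains all the points over $U\cup\{\zeta\}$. By properness it contains the preimage of an open neighborhood of $U\cup\{\zeta\}$. This contradicts the maximality of $U$.

Thus $Y_J$ is projective. Its orbit under $G$ is finite, and the normalized closure of the diagonal in the product of the models $gY_J$ is a $G$-invariant projective model.
\end{proof}

\subsection{A cocycle of divisors}
In the next two statements $G$ is moderate, $X$ is adapted, and the ideals $\fb_g$ are defined by a very ample divisor $H$ on $X$.

\begin{lemma}\label{lemma_cocycle}
Suppose that $g\mapsto v(\fb_g)$ is bounded for each $v\in\cV$. After replacing $G$ by a subgroup of finite index, there are functions $\psi_g\in\cB$ and a vector space $\cB_1$ of $\QQ$-divisors supported on $\partial X$ such that:
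\begin{enumerate}
\item[\textup{(1)}] $\psi_g(v)=(\psi_g)_X(v)-v(\fb_g)$, and the traces $(\psi_g)_X$ form a finite set;
\item[\textup{(2)}] $\psi_{gh}-\psi_g-g\psi_h\in\cB_1$;
\item[\textup{(3)}] the elements of $\cB_1$ are $G$-invariant functions on $\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_base} all the forms $m_v$ are bounded, so $W=W(G)$ is contained in $N^1(X)$. Let $\cB_1=\{\psi\in\cB\mid[\psi]\in W\}$. By \eqref{eq_m} this is the space of divisors supported on $\partial X$ whose class lies in $W$. The group $G$ acts on $\cB_1$ with bounded orbits and preserves the lattice of integer-valued functions. So (3) holds for a subgroup of finite index.

By Lemma~\ref{lemma_trivial} we may also assume that $gH\equiv H+[\psi_g]\pmod W$ with $\psi_g\in\cB$. This gives (2), and applying $m_X$ gives the formula in (1). The integral classes $(gH)_X$ are bounded modulo $W$, so they take finitely many values modulo $W$. Hence the traces $(\psi_g)_X$ take finitely many values modulo $\cB_1$. It remains to adjust each $\psi_g$ by an element of $\cB_1$.
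\end{proof}

\begin{proposition}\label{prop_model}
Suppose that for each $G$-orbit $\Omega\subset\cV$ the numbers $v(\fb_g)$, with $v\in\Omega$ and $g\in G$, are bounded. Then $G$ is regularizable.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma_chow} we may pass to subgroups of finite index, and it suffices to find an invariant complete model. Take $\psi_g$ and $\cB_1$ as in Lemma~\ref{lemma_cocycle}.

\emph{Step 1: we may assume that $\psi_{gh}=\psi_g+g\psi_h$.}
Let $\mathcal S$ be the span of $\cB_1$ and the $\psi_g$. It is $G$-invariant. Fix $P\in\partial X$ and put $\Omega=GP$. The level sets of the functions $\psi|_\Omega$, $\psi\in\mathcal S$, generate a $G$-invariant Boolean algebra $\mathfrak A$. By the hypothesis and Lemma~\ref{lemma_cocycle}(1), there is an integer $M$ such that every element of $\mathfrak A$ is a Boolean combination of sets
\[
\{v\in\Omega\mid v(\fa)\geqslant j\},\qquad \fa\subset\cO_X,\quad j\leqslant M.
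\]
For each $v\in\Omega$, write the completed valuation ring as a power series ring over its residue field. This gives an arc on $X$, hence a point of the scheme $J_M(X)$ of $M$-jets. The sets above are preimages of closed subsets of $J_M(X)$. So $\mathfrak A$ is a subalgebra of a quotient of the algebra of constructible subsets of $J_M(X)$.

The Stone space of the latter algebra is $J_M(X)$ with the constructible topology. It is scattered, because in any non-empty subset a point with minimal Zariski closure is isolated. Having a scattered Stone space passes to quotients and subalgebras \cite[\S17]{Kop}. Therefore the last non-empty Cantor--Bendixson derivative of the Stone space of $\mathfrak A$ is a finite $G$-invariant set. Evaluation at one of its points is a linear form $\lambda_P\colon\mathcal S\to\QQ$ which is invariant under a subgroup of finite index. It satisfies $\lambda_P(\psi)=\psi(P)$ for $\psi\in\cB_1$, and it takes finitely many values on the $\psi_g$.

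The map $(\lambda_P)\colon\mathcal S\to\QQ^{\partial X}$ is injective on $\cB_1$. Composing it with a linear retraction and shrinking $G$, we get an invariant projection $\rho\colon\mathcal S\to\cB_1$. Replace $\psi_g$ by $\psi_g-\rho(\psi_g)$. Property (1) of Lemma~\ref{lemma_cocycle} is preserved, and now $\psi_{gh}-\psi_g-g\psi_h\in\cB_1\cap\ker\rho=0$. In particular $\psi_1=0$.

\emph{Step 2: gluing.}
Choose $q>0$ such that all the divisors $q(\psi_g)_X$ are integral. The fractional ideals $\fa_g=\fb_g^q\cdot\cO_X(q(\psi_g)_X)$ satisfy $v(\fa_g)=-q\psi_g(v)$, and all of them lie in one invertible sheaf. So $\fa=\sum_g\fa_g$ is coherent and is the sum of finitely many $\fa_g$. Put $\Psi(v)=-v(\fa)=q\max_g\psi_g(v)$. The cocycle identity gives
\[
h\Psi=\Psi-q\psi_h\qquad(h\in G).
\]
Let $X^+$ be the normalized blow-up of $\fa$. Write $\fa_h\cO_{X^+}=\fc_h\cdot\fa\cO_{X^+}$, and let $U_h$ be the complement of the zero set of the ideal $\fc_h$. Finitely many $U_h$ cover $X^+$. Put $U=U_1$.

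The ideals $\fc_h$ on $X^+$ and $h\fc_1$ on $hX^+$ both define the $b$-divisor $h\Psi$. Hence a valuation ring of $\KK/k$ has a center on $U_h$ if and only if it has a center on the model $hU$. On $U_h$ the ideal generated by $\fb_h$ is invertible, so $U_h\to hX$ is a morphism. Since $v(h\fa)=-(h\Psi)(v)=0$ for all $v$ centered on $U_h$, the fractional ideal $h\fa$ generates $\cO_{U_h}$. So this morphism lifts to $hX^+$, and it maps $U_h$ into $hU$.

Now let a valuation ring have centers on both $U$ and $hU$. Its center on $U$ lies in $U_h$, so the local ring of this center dominates the local ring of the center on $hU$. By symmetry the two local rings are equal. Consequently every valuation ring of $\KK/k$ dominates exactly one of the local rings of the models $hU$, $h\in G$, and finitely many of these models suffice. By the valuative criteria, the $hU$ glue to a complete model. It is $G$-invariant by construction.
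\end{proof}

\subsection{Proof of Theorem \ref{thm_numerical}}
The group $G$ is moderate. We first show that $\|m_X(g\alpha)\|$ is bounded on $G$ for every $\alpha\in\cC$. For $\alpha\in N^1(X)$ this follows from condition (3), \eqref{eq_izumi} and \eqref{eq_base}.

The Cartier $b$-divisor $\Delta_g=A_{gX}-A_X$ has bounded norm and class $K_X-gK_X$. Hence $(\Delta_g)_X=\Delta_g-m_X(gK_X)$ has bounded norm. This divisor is effective, with coefficient at least $1$ along every element of $\cP(X)\setminus\cP(gX)$. Let $\psi$ be a Cartier $b$-divisor which vanishes on $\cP(X)$. Then $\|g\psi\|$ is bounded and $g\psi$ vanishes on $\cP(gX)$, so $|(g\psi)_X|\leqslant\|g\psi\|\,(\Delta_g)_X$. Thus $m_X(g[\psi])=(g\psi)_X-g\psi$ has bounded norm. By \eqref{eq_m} this covers all of $\cC$.

Take an adapted model $X'\to X$ with a very ample divisor $H'$. Since $m_{X'}(Z)=m_X(Z)-m_X(Z)_{X'}$, the functions $m_{X'}(gH')$ have bounded norm. As $A_X$ is bounded on each orbit, Proposition~\ref{prop_model} applies to~$X'$. \qed

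\section{Limits of base ideals}\label{sect_limits}

A limit of normalized ideals is usually not determined on any model. We show that it is when the ideals are controlled by chains of bounded length. No group appears in this section.

\begin{proposition}\label{prop_limit}
Fix $N$. For each $n$, let $\fb_n\subset\cO_X$ be an ideal whose zero set has codimension at least~$2$. Suppose that the function $v\mapsto v(\fb_n)$ is a linear combination of the exceptional divisors of some chain of length at most $N$ which starts at $X$. If $t_n>0$ and the functions $v\mapsto v(\fb_n)/t_n$ converge for the norm $\|\cdot\|$ to a function $\theta\colon\cV\to\RR$, then $\theta$ is an $\RR$-Cartier $b$-divisor.
\end{proposition}

Fix a non-principal ultrafilter on the integers $n$. Limits and the words ``almost all $n$'' refer to it. We may assume that the $n$-th chain is $X=Y_{0,n},\dots,Y_{N,n}$, and that the direction of the $j$-th step does not depend on $n$. Let $E_{j,n}$ be the exceptional divisors and put $e_j(v)=\lim E_{j,n}(v)$. By Lemma~\ref{lemma_chain} this is an integer between $0$ and $d^NA_X(v)$. On any finite subset of $\cV$ we have $E_{j,n}=e_j$ for almost all $n$, so there $\theta$ agrees with a combination of the $e_j$. The span of the $e_j$ is finite-dimensional, and therefore
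\begin{equation}\label{eq_theta}
\theta=a_1e_1+\dots+a_Ne_N\qquad\text{for some }a_j\in\RR .
\end{equation}
The $e_j$ need not be Cartier, since the centers may converge to formal subvarieties. For this reason we pass to completions.

\subsection{The local setting}
A \emph{modification} of a regular scheme is a regular scheme which is projective and birational over it. We define \emph{admissible} schemes $T$, each with a closed subset $T_0$, as follows.
\begin{itemize}
\item The scheme $X$ is admissible, with $X_0=X$.
\item A modification of an admissible $T$ is admissible, with the preimage of $T_0$.
\item If $T$ is admissible and $p\in T_0$ is not the generic point of $T$, then $\Spec\cO_{T,p}$ and $\Spec\widehat\cO_{T,p}$ are admissible, each with its closed point.
\end{itemize}
These are integral regular excellent $\QQ$-schemes. Log resolutions exist on them, and the order of an ideal is upper semicontinuous \cite{Hir}. Let $\cV(T)$ be the set of divisorial valuations over $T$ with center in $T_0$; for a local ring $R$ we write $\cV(R)$. Completion does not change the divisorial valuations centered at the closed point. So restriction to $\KK$ identifies $\cV(T)$ with a subset of $\cV$.

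Jonsson and Musta\c t\u a \cite[\S5]{JM} define the log discrepancy of any real valuation $u$ centered on $T$ by
\[
A_T(u)=\sup\sum_i u(D_i)A_T(\ord_{D_i}),
\]
where $\sum D_i$ runs over the simple normal crossing divisors on modifications of $T$. They show that \eqref{eq_izumi} holds for $u$, that $A_T(u)=A_{T'}(u)+u(K_{T'/T})$ for a modification $T'$, and that log discrepancy does not increase under restriction along a regular morphism. It follows that $A_X(u|_\KK)\leqslant C_TA_T(u)$ for some constant $C_T$. We call $u$ \emph{tempered} if $A_T(u)<\infty$.

\begin{lemma}\label{lemma_density}
Let $T$ be $X$ or a local admissible scheme. Let $D$ be a real linear combination of functions $u\mapsto u(\fa)$, where the $\fa$ are non-zero ideals on $T$. If $|D|\leqslant\varepsilon A_T$ on $\cV(T)$, then this holds for all tempered valuations.
\end{lemma}

\begin{proof}
Take a log resolution of the ideals, including the maximal ideal in the local case. By the definition of $A_T$, it suffices to prove the inequality for each component $E$ of the resulting normal crossing divisor. This is given unless $T$ is local and $E$ is not in the closed fiber. In that case $E$ meets a component $E'$ of the closed fiber. The monomial valuation with weights $(s,1)$ along $(E,E')$ lies in $\cV(T)$, so $|sD(E)+D(E')|\leqslant\varepsilon(sA_T(E)+A_T(E'))$. Now let the integer $s$ tend to infinity.
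\end{proof}

By Lemma~\ref{lemma_density} for $X$, the limit $\theta(u)=\lim u(\fb_n)/t_n$ exists for every tempered valuation $u$ on every admissible $T$, and
\begin{equation}\label{eq_uniform}
|\theta(u)-u(\fb_n)/t_n|\leqslant\varepsilon_nC_TA_T(u),\qquad\varepsilon_n\to0.
\end{equation}
The trace $\theta_T=\sum\theta(\ord_P)P$, taken over the prime divisors of $T$, is a finite sum. Indeed $\theta_X=0$, and each operation above preserves finiteness.

Let $U\subset T$ be open. We say that $\theta$ is \emph{determined on $T$ over $U$} if $\theta(u)=u(\theta_T)$ for all tempered $u$ centered in $U$. We say that $\theta$ is \emph{Cartier over $U$} if it is determined on some modification of $T$ over the preimage of $U$. From \eqref{eq_uniform} and Lemma~\ref{lemma_density} we obtain the following.

\begin{corollary}\label{cor_density}
Let $T$ be local. If $\theta$ agrees on $\cV(T)$ with a function $D$ as in Lemma~\textup{\ref{lemma_density}}, then $\theta$ is Cartier over $T$.
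\end{corollary}

For a point $p\in T$ put $\mu_T(p)=\theta(\ord_p)-\ord_p(\theta_T)$, and let $S_T=\{p\mid\mu_T(p)\neq0\}$.

\begin{lemma}\label{lemma_closed}
Suppose that $\theta$ is determined on $T$ over $T\setminus T_0$. Then $S_T$ is closed, and $\theta$ is determined on $T$ over $T\setminus S_T$.
\end{lemma}

\begin{proof}
Write $\fb_n\cO_T=\fc_n\cO_T(-D_n)$, where $D_n=\sum_P\ord_P(\fb_n)P$ and $P$ runs over the components of $\theta_T$. Then $D_n/t_n\to\theta_T$, so $u(\fc_n)/t_n\to\theta(u)-u(\theta_T)$. The convergence is uniform on the valuations $\ord_p$, because $A_T(\ord_p)\leqslant d$. Thus $\mu_T$ is non-negative and upper semicontinuous. It vanishes off $T_0$. On $T_0$ it takes finitely many values by \eqref{eq_theta}, since the integers $e_j(\ord_p)$ are bounded there. Hence $S_T$ is closed.

If $u$ is tempered with center $p\notin S_T$, then $u(\fc_n)/t_n\leqslant A_T(u)\ord_p(\fc_n)/t_n\to0$.
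\end{proof}

Call an admissible local ring \emph{critical} if $\theta$ is Cartier over its punctured spectrum but not over its spectrum.

\begin{lemma}\label{lemma_critical}
If $\theta$ is Cartier over $T\setminus T_0$ but not over $T$, then $\cO_{T,p}$ is critical for some $p\in T_0$.
\end{lemma}

\begin{proof}
Any two modifications are dominated by a third, so there is a largest open set $U\supset T\setminus T_0$ over which $\theta$ is Cartier. Let $p$ be a generic point of $T\setminus U$. Then $\theta$ is Cartier over the punctured spectrum of $\cO_{T,p}$. Suppose that it is Cartier over the whole spectrum. Extending ideals from $\cO_{T,p}$ to $T$, we find a modification $T'$ on which $\theta$ is determined both over $U$ and over $\Spec\cO_{T,p}$. By Lemma~\ref{lemma_closed} the image of $S_{T'}$ in $T$ is closed, it does not contain $p$, and $\theta$ is Cartier over its complement. So $p\in U$, a contradiction.
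\end{proof}

\subsection{Descent from the completion}
The proof of the next lemma uses a valuative argument of the kind familiar from flattening by blow-ups \cite{RG}.

\begin{lemma}\label{lemma_descent}
If $(R,\fm)$ is critical, then so is its completion $\widehat R$.
\end{lemma}

\begin{proof}
For a modification $Y$ of $\Spec R$, the scheme $\widehat Y=Y\times_R\widehat R$ is a modification of $\Spec\widehat R$ with the same closed fiber. Choose $Y$ on which $\theta$ is determined off the closed fiber. Then the same is true on $\widehat Y$. Suppose that $\theta$ is determined everywhere on a modification $V\to\widehat Y$. We have to show that $\theta$ is Cartier over $\Spec R$.

Let $F$ be the difference between $\theta_V$ and the pull-back of $\theta_Y$. It is supported on the closed fiber $V_0$.

\emph{Step 1: $-\theta_V$ is nef on $V_0$.}
Let $\Gamma\subset V_0$ be a curve. Choose a modification $V'\to V$ with a prime divisor $E$ which maps onto $\Gamma$, and let $L$ be ample on $E$. Put $D_n=\sum_P\ord_P(\fb_n)P$, where $P$ runs over $E$ and the components of $\theta_{V'}$. An element of $\fb_n\widehat R$ of minimal order along $E$ gives a non-zero section of $\cO(-D_n)|_E$. So $-D_n|_E\cdot L^{\dim E-1}\geqslant0$. In the limit we get $-\theta_{V'}|_E\cdot L^{\dim E-1}\geqslant0$, and this number is a positive multiple of $-\theta_V\cdot\Gamma$.

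In particular, $-F$ is nef on the fibers of $V\to Y$ over points of $Y_0$.

\emph{Step 2: a valuation ring.}
Let $\cO$ be a valuation ring of the fraction field of $R$ which dominates $R$, and let $\kappa$ be its residue field. Choose $z\in\fm$ with $\fm\cO=z\cO$. The $z$-adic completion $\widehat\cO$ is a valuation ring with fraction field $\widehat\cO[1/z]$, and it receives a map from $\widehat R$. Let $\cX$ be the closure of the generic fiber in $V\times_{\widehat Y}\Spec\widehat\cO$. Its closed fiber $\cX_\kappa$ is a closed subset of $V_\kappa=V\times_Y\Spec\kappa$.

We claim that $F$ is numerically trivial on $\cX_\kappa$. Let $\cX'$ be a reduced irreducible component of $\cX$ whose generic fiber has dimension $e$. It is flat and projective over $\widehat\cO$. Hence it is finitely presented, and its closed fiber has pure dimension $e$ \cite[Tags 053E, 0B2J]{Stacks}. We may assume that $e\geqslant1$. Let $L$ be relatively ample. The line bundles attached to the components of $F$ are trivial on the generic fiber. Intersection numbers are constant in flat families, so $F\cdot L^{e-1}\cdot\cX'_\kappa=0$. Since $-F$ is nef, it has degree zero on every component of $\cX'_\kappa$, and so is numerically trivial there.

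\emph{Step 3: descent to a model.}
Let $Y'$ run over the modifications of $Y$, and let $p'\in Y'$ be the center of $\cO$. Then $\cO=\varinjlim\cO_{Y',p'}$. Let $\Gamma'\subset V\times_YY'=V\times_{\widehat Y}\widehat{Y'}$ be the graph of the birational map $V\dashrightarrow\widehat{Y'}$, and let $\Phi'\subset V_\kappa$ be its preimage. The sets $\Phi'$ are closed, and they decrease as $Y'$ grows.

Let $x\in V_\kappa\setminus\cX_\kappa$. Then $z^s=0$ near $x$ in $V\times_{\widehat Y}\Spec\widehat\cO$, for some $s$. Modulo $z^{s+1}$ this scheme coincides with $V\times_Y\Spec\cO$. So in the local ring of $V\times_Y\Spec\cO$ at $x$ we have $z^s\in(z^{s+1})$, and hence $z^s=0$. That ring is the direct limit of the local rings of the schemes $V\times_YY'$ at the images of $x$. Thus $z^s=0$ in one of them. Since $z\ne0$ on the integral scheme $\Gamma'$, we get $x\notin\Phi'$ for this $Y'$.

The space $V_\kappa$ is Noetherian, so $\Phi'\subset\cX_\kappa$ for some $Y'$. By Step 2, the divisor $F$ is then numerically trivial on the fiber of $\Gamma'$ over $p'$.

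We deduce that $\mu_{Y'}(p')=0$. This is clear if the codimension $c$ of $p'$ is $1$. Otherwise work over the local ring of $\widehat{Y'}$ at $p'$. Let $B$ be the blow-up of the closed point, with exceptional divisor $E$, and let $\tau\colon V'\to B$ be a modification which dominates $\Gamma'$. Let $F'$ be the difference between $\theta_{V'}$ and the pull-back of $\theta_{Y'}$. It is numerically trivial on the closed fiber, and $\tau_*F'=\mu_{Y'}(p')E$. By the projection formula
\[
0=F'\cdot(\tau^*E)^{c-1}=\mu_{Y'}(p')E^c=\pm\mu_{Y'}(p').
\]

\emph{Step 4: compactness.}
We have shown that every valuation ring of the fraction field which contains $R$ has its center outside $S_{Y'}$ for some $Y'$; if it does not dominate $R$, take $Y'=Y$. By Lemma~\ref{lemma_closed} this is an open condition on the Riemann--Zariski space of $R$. That space is quasi-compact, so finitely many $Y'$ suffice. By Lemma~\ref{lemma_closed} again, $\theta$ is determined on any modification which dominates all of them.
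\end{proof}

\subsection{Following the chains}
The following construction is a simple relative of the generic limits of ideals in \cite{dFM}.

\begin{lemma}\label{lemma_limit_ideal}
Let $(R,\fm)$ be a complete admissible local ring and let $r_n\in R$. Then there are an ideal $J\subset R$ and elements $r_n'\in J$ such that $v(r_n-r'_n)\to\infty$ and $v(r_n)\to v(J)$ for all $v\in\cV(R)$.
\end{lemma}

\begin{proof}
Since $R/\fm^s$ is Artinian, there is a smallest ideal $J_s\supset\fm^s$ which contains $r_n$ for almost all $n$. Minimality gives $J_{s+1}+\fm^s=J_s$. By completeness, $J=\bigcap J_s$ satisfies $J+\fm^s=J_s$. So we can choose $r'_n\in J$ with $\ord_\fm(r_n-r_n')\to\infty$. This gives the first limit and the inequality $\lim v(r_n)\geqslant v(J)$. If the inequality were strict, the ideal $\{r\mid v(r)>v(J)\}$ would contain a power of $\fm$ and almost all $r_n$. It would then contain $J$, which is absurd.
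\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop_limit}}]
Say that an admissible local ring $R$ \emph{follows step $j$} if there are points $x_n\in Y_{j,n}$ and maps of sets $\iota_n\colon\cO_{x_n}\to R$ with the following two properties for every $v\in\cV(R)$. The center of $v$ on $Y_{j,n}$ is $x_n$ for almost all $n$, and
\begin{equation}\label{eq_follow}
\inf_{a\in\cO_{x_n}}v(a-\iota_na)\longrightarrow\infty .
\end{equation}

Suppose that $\theta$ is not Cartier over $X$. We construct critical rings $R_0,\dots,R_N$, each dominating the previous one, such that $R_j$ follows step $j$ and each of $e_1,\dots,e_j$ is given on $\cV(R_j)$ by a non-zero ideal of $R_j$. For $j=N$ this contradicts \eqref{eq_theta} and Corollary~\ref{cor_density}.

Lemma~\ref{lemma_critical} gives a critical ring $R_0=\cO_{X,p}$. It follows step $0$, with $x_n=p$ and $\iota_n=\mathrm{id}$.

Suppose that $R_j$ is constructed. Its completion $R$ is critical by Lemma~\ref{lemma_descent}, and it follows step $j$. The next step of the $n$-th chain either contracts a divisor of $Y_{j,n}$ or blows up a center in $Y_{j,n}$. Let $a_{1,n},\dots,a_{d,n}\in\cO_{x_n}$ generate the ideal of this divisor or center. Apply Lemma~\ref{lemma_limit_ideal} to each sequence $\iota_na_{i,n}$. We get ideals $J_i\subset R$ and elements $r_{i,n}\in J_i$ such that
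\[
v(a_{i,n}-r_{i,n})\to\infty,\qquad v(a_{i,n})\to v(J_i)\qquad(v\in\cV(R)).
\]
With $J=\sum J_i$ we have $e_{j+1}(v)=v(J)$ on $\cV(R)$. In particular $J\neq0$.

If the step is a contraction, take $R_{j+1}=R$, replace $x_n$ by its image, and restrict $\iota_n$.

If the step is a blow-up, take a modification $V\to\Spec R$ on which $J$ becomes invertible. By Lemma~\ref{lemma_critical} there is a point $p$ in the closed fiber such that $R'=\cO_{V,p}$ is critical. We show that $R'$ follows step $j+1$, so that we can take $R_{j+1}=R'$.

After renumbering, $JR'=J_1R'$. For almost all $n$ we have $\ord_p(r_{1,n})=\ord_p(J)$, so $r_{1,n}$ generates $JR'$. Hence $\rho_{i,n}=r_{i,n}/r_{1,n}$ lies in $R'$. Since $v(a_{1,n})$ has a finite limit,
\[
v\left(a_{i,n}/a_{1,n}-\rho_{i,n}\right)\to\infty\qquad(v\in\cV(R')).
\]
The ring $B_n=\cO_{x_n}[a_{2,n}/a_{1,n},\dots,a_{d,n}/a_{1,n}]$ is a chart of $Y_{j+1,n}$ over $\Spec\cO_{x_n}$. Write each $b\in B_n$ as a polynomial in the $a_{i,n}/a_{1,n}$. Define $\iota_n'b\in R'$ by applying $\iota_n$ to the coefficients and substituting the $\rho_{i,n}$. Since $v\geqslant0$ on $R'$, the ultrametric inequality gives \eqref{eq_follow} for $B_n$ and $\iota'_n$, whatever the degrees of the polynomials.

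In particular, for each $v\in\cV(R')$ and almost all $n$, the valuation $v$ is non-negative on $B_n$, and $v(b)>0$ exactly when $\iota'_nb$ is not a unit. So for almost all $n$ the center of $v$ on $Y_{j+1,n}$ is the center $x_n'$ of $\ord_p$. Finally, write each element of $\cO_{x_n'}$ as $b/s$, with $b,s\in B_n$ and $s$ invertible at $x'_n$, and send it to $\iota_n'b/\iota'_ns$. This preserves \eqref{eq_follow}, and the induction is complete.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sect_proof}

Necessity was explained in the introduction. Suppose that $\ell$ is bounded on $G$. Then $G$ is moderate. We may replace $X$ by a higher model and, by Lemma~\ref{lemma_chow}, $G$ by a subgroup of finite index. We take $X$ adapted. For every $g\in G$ fix a chain of length at most $N$ from $X$ to $gX$, and let $E_{1,g},\dots,E_{N,g}$ be its exceptional divisors, padded with zeros if necessary. Lemma~\ref{lemma_chain} has the following consequence, which we use repeatedly:
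\begin{equation}\label{eq_few}
\text{for each orbit }\Omega\subset\cV,\text{ the integers }E_{j,g}(v)\text{ with }v\in\Omega\text{ and }g\in G\text{ are bounded.}
\end{equation}

\subsection{The unbounded directions}

\begin{lemma}\label{lemma_finite}
The space $W(G)$ is finite-dimensional and contained in $\cM$.
\end{lemma}

\begin{proof}
For $\eta\in\cW^\vee$ define $x_\eta\colon G\to N^1(X)^*$ by $x_\eta(g)(\alpha)=\eta(g^{-1}\alpha)$. By \eqref{eq_m} and \eqref{eq_form},
\[
x_\eta(hg)(\alpha)=x_\eta(g)\big((h^{-1}\alpha)_X\big)-\sum_i c_i\, m_X(h^{-1}\alpha)(gv_i).
\]
Fix $h$. By Lemma~\ref{lemma_chain}(3) the last sum, as a linear form in $\alpha$, is determined by the integers $E_{j,h^{-1}}(gv_i)$. By \eqref{eq_few} the number of possibilities is bounded independently of $h$. So $x_\eta$ satisfies the hypothesis on fibers in Lemma~\ref{lemma_neumann}.

Let $w_0,\dots,w_N\in\cV$. As $g$ varies, only finitely many $N\times(N+1)$ matrices $(E_{j,g}(w_i))$ occur. Choose a non-zero rational vector $b$ in the kernel of each, and put $\eta_b=\sum b_im_{w_i}$. By Lemma~\ref{lemma_chain}(3), for every $g$ one of the forms $x_{\eta_b}(g)$ is zero. By Lemma~\ref{lemma_neumann} one of the $\eta_b$ is bounded. Thus any $N+1$ of the forms $m_v$ are linearly dependent modulo bounded forms, and $\dim W(G)\leqslant\dim N^1(X)+N$.

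For an ultrafilter $\omega$ on $G$, let $e_{j,\omega}$ be the pointwise limit of $E_{j,g}$. Let $L_\omega$ be the space of classes $Z$ such that $m_X(Z)$ agrees off $\cP(X)$ with a rational combination of the $e_{j,\omega}$. It is finite-dimensional and contains $N^1(X)$. Since the $e_{j,\omega}$ are integer-valued and at most $d^NA_X$, it is contained in $\cM$.

Let $B_\omega\subset\cW^\vee$ consist of the forms $\eta$ such that $\lim_\omega|\eta(g\alpha)|<\infty$ for all $\alpha\in N^1(X)$. A form $\eta$ which vanishes on $L_\omega$ is a finite sum $\sum c_vm_v$ over $v\notin\cP(X)$, with $\sum c_ve_{j,\omega}(v)=0$ for all $j$. By Lemma~\ref{lemma_chain}(3) it satisfies $\eta(g\alpha)=0$ for $\omega$-almost all $g$, so it lies in $B_\omega$. Therefore the annihilator $B_\omega^\perp$ is contained in $L_\omega$.

The space of bounded forms is $\bigcap_\omega B_\omega$. It has finite codimension, so it is the intersection of finitely many $B_\omega$. Hence $W(G)$ is the sum of the corresponding spaces $B_\omega^\perp$, and it lies in $\cM$.
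\end{proof}

Put $W=W(G)$. Replace $X$ by a higher model, changing $N$ and the chains accordingly, so that $W\cap\cC\subset N^1(X)$. Then $m_X$ embeds the $G$-module
\[
\overline W=W/(W\cap\cC)
\]
into $\cB$ as a vector space. The classes in $W$ which are integral on all models form a $G$-invariant lattice in $W$, so $G$ preserves a lattice in $\overline W$. By Lemma~\ref{lemma_trivial} we may assume that for every very ample divisor $H$ on $X$ and every $g\in G$ there is a decomposition
\begin{equation}\label{eq_decomposition}
gH=H+Z_g+[\chi_g],\qquad Z_g\in W,\quad\chi_g\in\cB.
\end{equation}

\begin{lemma}\label{lemma_linear}
Let $G_1\subset G$ be a subgroup which is abelian or acts trivially on $\overline W$. Suppose that the decompositions \eqref{eq_decomposition} for $h\in G_1$ can be chosen so that $G_1$ fixes the images $\overline Z_h\in\overline W$. Then $g\mapsto m_v(gH)$ is bounded on $G_1$ for every $v\in\cV$.
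\end{lemma}

\begin{proof}
Put $y(g)=m_v(gH)\geqslant0$ and $c(g,h)=y(gh)-y(g)$ for $g,h\in G_1$. We check the hypotheses of Lemma~\ref{lemma_oscillation}. The first is clear.

Since $g$ fixes $\overline Z_h$, we have $c(g,h)=m_v(Z_h)+m_v([g\chi_h])$. By \eqref{eq_form}, for fixed $h$ this is determined by the values of $\chi_h$ at the points $g^{-1}v_i$, for a fixed finite set of $v_i$. Applying $m_X$ to \eqref{eq_decomposition} gives
\[
\chi_h=m_X(Z_h)+(\chi_h)_X-m_X(hH).
\]
So $\chi_h$ is a linear combination of a fixed basis of $m_X(W)$, the divisors in $\partial X$, and the $E_{j,h}$. On the orbits of the $v_i$ these functions take values in a finite set which does not depend on $h$. This gives the second hypothesis.

For the third, we need $y(gh)-y(h)$ to be bounded in $h$ for fixed $g$. If $G_1$ is abelian, this difference is $c(h,g)$, which takes finitely many values. If $G_1$ acts trivially on $\overline W$, the form $Z\mapsto m_v(gZ)-m_v(Z)$ vanishes on $W$ and is therefore bounded.

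By Lemma~\ref{lemma_oscillation}, the numbers $c(1,h)-c(h^{-1},h)=y(h)+y(h^{-1})$ are bounded. Both terms are non-negative, so $y$ is bounded.
\end{proof}

\begin{lemma}\label{lemma_finite_order}
Every $f\in G$ acts on $\overline W$ with finite order.
\end{lemma}

\begin{proof}
Let $H$ be very ample on $X$, and write $fH=H+Z_1+[\chi_1]$ as in \eqref{eq_decomposition}. Define $Z_n$ and $\chi_n$ for $n\in\ZZ$ by
\[
Z_0=0,\quad\chi_0=0,\quad Z_{n+1}=Z_1+fZ_n,\quad\chi_{n+1}=\chi_1+f\chi_n.
\]
Then $f^nH=H+Z_n+[\chi_n]$. For $n>0$ we have $\chi_n=\sum_{0\leqslant i<n}f^i\chi_1$, so $\|\chi_n\|=O(n)$ and
\begin{equation}\label{eq_error}
\|m_X(f^nH)-m_X(Z_n)\|=O(n).
\end{equation}

We claim that $t_n=\|m_X(Z_n)\|$ is $O(n)$. Otherwise there is a subsequence along which $t_n/n\to\infty$ and $m_X(Z_n)/t_n$ converges to a non-zero element $\theta$ of the real span of $m_X(W)$. By \eqref{eq_error}, the functions $v\mapsto v(\fb_{f^n})/t_n$ converge to $\theta$ in norm. By Lemma~\ref{lemma_chain}(3) and Proposition~\ref{prop_limit}, we have $\theta=\theta_Y$ for some model $Y$. Write $\theta=\sum a_im_X(Z^{(i)})$, where $Z^{(i)}\in W$ and the real numbers $a_i$ are linearly independent over $\QQ$. The equation $\theta=\theta_Y$ is a system of rational linear conditions, so each $m_X(Z^{(i)})$ satisfies it. Then $Z^{(i)}\in W\cap\cC\subset N^1(X)$ and $\theta=0$, a contradiction.

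Since $f$ preserves a lattice in $\overline W$, the sequence $\overline Z_n$ satisfies a linear recurrence whose minimal polynomial is monic and integral, with non-zero constant term. By the claim its roots have absolute value at most $1$. By Kronecker's theorem they are roots of unity. So for some $q>0$ the sequence $\overline Z_{qn}$ is polynomial in $n$, and by the claim $\overline Z_{qn}=n\overline Z_q$. As $Z_{2q}=Z_q+f^qZ_q$, the element $f^q$ fixes $\overline Z_q$. Lemma~\ref{lemma_linear} for the group $\langle f^q\rangle$ shows that $m_v(f^{qn}H)$ is bounded in $n$ for every $v$.

Choose $q$ which works for a basis of $N^1(X)$ consisting of very ample classes. Then $m_v(f^{qn}Z)$ is bounded for all $Z\in\cM$, and in particular for $Z\in W$. The forms $m_v$ separate the points of $\overline W$. So $f^q$ has bounded orbits in $\overline W$, and since it preserves a lattice, it has finite order.
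\end{proof}

\subsection{End of the proof}
By Lemma~\ref{lemma_finite_order}, the image of $G$ in $\GL(\overline W)$ is a torsion subgroup of some $\GL(r,\ZZ)$. It is therefore finite, and we may assume that it is trivial. Fix a very ample divisor $H$ on $X$. By Lemma~\ref{lemma_linear}, the function $g\mapsto v(\fb_g)$ is bounded for each $v\in\cV$.

It remains to make this bound uniform along orbits. Shrink $G$ and take the functions $\psi_h$ of Lemma~\ref{lemma_cocycle}. Fix $v\in\cV$ and put
\[
c(g,h)=\psi_h(g^{-1}v).
\]
Hypothesis (1) of Lemma~\ref{lemma_oscillation} follows from parts (2) and (3) of Lemma~\ref{lemma_cocycle}. Hypothesis (2) follows from \eqref{eq_few}, because $\psi_h$ is a linear combination of the divisors in $\partial X$ and the $E_{j,h}$. Hypothesis (3) holds because $c(g,h)$ is bounded in $h$ for each $g$. So the oscillation of $c(\cdot,h)$ is bounded. As $c(1,h)$ is bounded too, $c$ is bounded on $G\times G$.

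The finitely many traces $(\psi_h)_X$ are bounded on the orbit $Gv$. Hence $w(\fb_h)$ is bounded for $w\in Gv$ and $h\in G$. By Proposition~\ref{prop_model} the group $G$ is regularizable. \qed

\begin{proof}[Proof of Corollary \textup{\ref{cor_product}}]
The function $\ell$ is bounded on each $G_i$ and subadditive, so it is bounded on $G$. Now apply Theorem~\ref{thm_main}. The groups in (1) and (2) are products of finitely many regularizable cyclic subgroups. For $n\geqslant3$, the group $\SL(n,\ZZ)$ is a product of finitely many conjugates of $\langle e_{12}(1)\rangle$ by \cite{CK}, which gives (3).
\end{proof}

\section{Examples}\label{sect_examples}

\subsection{Logarithmic growth}
Let $X=(\p^1)^3$ and $f(x,y,z)=(x,xy,z)$. The map $f^n$ sends the valuation of the divisor $\{x=0\}$ to the monomial valuation with weights $(1,n,0)$, whose log discrepancy is $n+1$. By Lemma~\ref{lemma_chain} we get $\ell(f^n)\geqslant\log_3(n+1)$. On the other hand, $f$ is an elementary matrix in the group $\SL(3,\ZZ)$ of monomial maps, where the word length of $f^n$ is $O(\log n)$ \cite{LMR}. Thus
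\[
\ell(f^n)\asymp\log n .
\]
So the alternative between bounded and linear growth, which holds for surfaces, fails in dimension $3$. In particular, boundedness in Theorem~\ref{thm_main} cannot be weakened to $\ell(f^n)=O(\log n)$.

The iterates of $f$ satisfy conditions (1) and (3) of Theorem~\ref{thm_numerical}. Hence condition (2) cannot be omitted.

\subsection{Disconnected centers}
Let $X=\p^1\times\p^1$ and $f(x,y)=\big(x+1,\ xy/(x+\tfrac12)\big)$. Up to an automorphism, $f^n$ consists of elementary transformations in $2n$ distinct fibers. It is thus one blow-up of a disconnected smooth center followed by one blow-down to such a center. But it contracts $2n$ curves, so $f$ is not regularizable. Therefore the centers in Theorem~\ref{thm_main} must be irreducible.

Here conditions (2) and (3) of Theorem~\ref{thm_numerical} hold, so condition (1) cannot be omitted either.

\subsection{Blanc's pseudo-automorphism}
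Let $\varphi$ be the composition of the three involutions of \cite{Blanc} attached to general points of a very general complex cubic surface. It is a pseudo-automorphism of a smooth rational threefold, so counting contracted divisors gives no lower bound for $\ell(\varphi^n)$. By \cite[Theorem 1.3]{Kuz22} it is not regularizable. Theorem~\ref{thm_main} therefore shows that $\ell(\varphi^n)$ is unbounded. The same holds for every pseudo-automorphism to which the obstruction of \cite{Kuz22} applies.

\end{document}
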